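\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ar}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\begin{document}

\begin{center}
{\Large\bf THE QUENCHED DISPLACEMENT EXPONENT FOR DIFFUSIONS IN A PLANAR
GAUSSIAN INCOMPRESSIBLE DRIFT.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{5mm}

{\bf Abstract.}
{\small Let $X_t=W_t+\int_0^tV(X_s)\,ds$, where $V$ is a planar
divergence-free Gaussian field whose stream function has Hurst exponent
$H\in(0,1)$. For every such $H$ we prove that $|X_t|=t^{1/z+o(1)}$, almost
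surely and in all quenched moments, with $z=\max\{2-H,\,2+H-D\}$. Here $D$ is
the fractal dimension of the streamlines, whose existence we also prove. The
value $z=2-H$ predicted by Bouchaud and Georges is thus correct exactly when
$D\ge2H$. This holds for $H\le1/2$ and fails for $H\ge2/3$.}

\section{Introduction.}

This paper concerns the growth rate of the solution of
\begin{equation}\label{sde}
X_t=W_t+\int_0^tV(X_s)\,ds ,
\end{equation}
where $W$ is a planar Brownian motion and $V$ is an independent stationary
centered Gaussian field with $\operatorname{div}V=0$. The covariance of $V$
decays like $|x|^{-\beta}$, with $\beta=2-2H\in(0,2)$.

When $V$ is a shear flow, equation \eqref{sde} can be solved explicitly.
Avellaneda and Majda \cite{AM} used this to express the superdiffusive exponent
in terms of $\beta$. Annealed and quenched large deviations for the same model
were found by Castell and Pradeilles \cite{CP} and by Asselah and Castell
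\cite{AC}. Shear flows serve as a solvable substitute for isotropic flows, and
for the latter even the order of magnitude of $X_t$ has been unknown for most
$\beta$.

For isotropic flows, Bouchaud and Georges \cite{BG} predicted that
$|X_t|\approx t^{1/(2-H)}$ in every dimension. If $\beta>2$ the motion is
diffusive \cite{FP1}. The logarithmic superdiffusivity at $\beta=2$ was
established in \cite{TV,CHT,CMOW,ABK1}. For $\beta<2$, Komorowski and Olla
\cite{KO} proved power law bounds that do not match. The closest result to ours
is due to Armstrong, Bou-Rabee and Kuusi \cite{ABK2}, who prove the prediction
for small $H$, in all dimensions and with precise prefactors.

We determine the exponent in the plane for all $H\in(0,1)$. It depends on the
geometry of the streamlines. We show that the streamline through the origin has
diameter at least $R$ with probability $R^{-a+o(1)}$, for some $a\in(0,1-H]$,
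and that long streamlines have dimension $D=2-H-a$. The main result is that,
almost surely,
\begin{equation}\label{main}
\lim_{t\to\infty}\frac{\log|X_t|}{\log t}=\frac1z,\qquad
z=\max\{2-H,\ 2H+a\}=\max\{2-H,\ 2+H-D\}.
\end{equation}

The two terms come from two obstacles to leaving a disc of radius $R$. Write
$V=\nabla^\perp\psi$. First, $\psi$ varies by $R^H$ on the disc, and a flux
$R^H$ needs time $R^{2-H}$ to flush an area $R^2$. This is the prediction of
\cite{BG}. Second, the particle must cross closed streamlines whose levels fill
an interval of length $R^H$. Since $\psi(X_t)$ moves diffusively, it must spend
time $R^{2H}$ on them, and they occupy only a fraction $R^{-a}$ of the disc.
This is the time suggested by Freidlin--Wentzell averaging \cite{FW}. The idea
that the fractal geometry of streamlines governs planar transport is due to
Isichenko and Kalda \cite{IK} (see also \cite{FP2}), and we claim no priority
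for the heuristics.

The proof has a geometric part and an analytic part. The geometric part shows
that \emph{every} path on which the stream function is nearly constant has the
dimension given by a first moment computation. We attach a long piece of level
line to a given level line, as in Kesten's gluing of arms \cite{K2}, and
conclude by a counting argument modelled on his pattern theorem \cite{K1}. The
analytic part bounds the oscillation of solutions of
$\frac12\Delta u+V\cdot\nabla u=0$ by their energy, by induction on the scale.
Scale dependent inequalities for solutions are also central in
\cite{ABK1,ABK2}, but our induction needs no small parameter. If the bound fails,
the level curves of $u$ must follow those of $\psi$, and the geometric part shows
that this costs too much energy at a smaller scale.

Section \ref{cadre} contains the notation and the statements. Sections
\ref{upper} and \ref{lower} prove the upper and the lower bound on the length of
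level lines. Section \ref{oscil} proves the oscillation estimate, and Section
\ref{displ} derives \eqref{main} from it.

We do not compute $D$, which is studied non-rigorously in \cite{IK,KH}, and we
do not prove that $\{H:D\ge2H\}$ is an interval. The method is planar, and it
gives exponents but no scaling limit.

\section{Notations and results.}\label{cadre}

We write $B(x,r)$ for closed discs and $A(x;r,R)$ for closed annuli, and $B_r$,
$A(r,R)$ when $x=0$. A path \emph{crosses} an annulus if it lies in it and joins
the two circles. A set crosses it if it contains such a path. We denote by
$\NN(\Gamma,r)$ the largest number of points of $\Gamma$ at mutual distances at
least $r$. Up to constants, this is the number of squares of the grid $r\Z^2$
that meet $\Gamma$. The symbols $\PP,\EE$ refer to the field, and $P_x,E_x$ to
the diffusion started at $x$ in a fixed field. An event depending on a large
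parameter $N$ holds \emph{with overwhelming probability} (w.o.p.) if it fails
with probability $O(N^{-k})$ for every $k$. The constants $c,C$ never depend on
the large parameter.

\subsection{The Gaussian field.}

Fix $H\in(0,1)$ and a real even Schwartz function $\Theta$ with $\Theta(0)>0$.
We assume that
\begin{equation}\label{cov}
\EE\,[V(x)\otimes V(0)]=\int_{\R^2}e^{ik\cdot x}\,
\frac{k^\perp\otimes k^\perp}{|k|^{2+2H}}\,\Theta(k)^2\,dk .
\end{equation}
Then $V=\nabla^\perp\psi$, where $\nabla^\perp=(-\partial_2,\partial_1)$, $\psi$
is smooth and $\psi(0)=0$. Replacing $\Theta$ by $\Theta(0)$ in the spectral
representation of $\psi$ gives a L\'evy fractional Brownian field $\Psi$ on the
same probability space. The difference $\psi-\Psi$ is a H\"older continuous
stationary Gaussian field minus its value at $0$. By standard Gaussian
estimates, w.o.p.\ we have, on $B_R$,
\begin{equation}\label{logs}
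|\psi-\Psi|\le\log R,\qquad|V|\le\log R,\qquad
|\psi(x)-\psi(y)|\le|x-y|^H\log R ,
\end{equation}
and $\Psi$ oscillates by at most $\frac12\log R$ on each unit disc. When working
with $\Psi$ alone we use the representation
\begin{equation}\label{noise}
\Psi(x)=\int_0^\infty\!\!\int_{\R^2}
[\varphi_{y,r}(x)-\varphi_{y,r}(0)]\,r^{H-3/2}\,\mathcal W(dy,dr),\qquad
\varphi_{y,r}(x)=\varphi\Big(\frac{x-y}r\Big),
\end{equation}
where $\mathcal W$ is a white noise and $\varphi\ge0$ is smooth, radial,
supported in $B_1$ and suitably normalized.

We regard $\Psi$ as defined up to an additive constant. Its Cameron--Martin norm
$\|\cdot\|$ is a multiple of the $\dot H^{1+H}$ norm, so
$\|\chi(\cdot/r)\|=r^{-H}\|\chi\|$. Two standard facts will be used for
functions in $C_c^2$. The law of $\Psi+\chi$ has a positive density with respect
to that of $\Psi$, with all moments finite. And if $\chi_1,\dots,\chi_n$ are
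linearly independent, then by orthogonal projection and Hadamard's inequality
\begin{equation}\label{CM}
\Psi=\Psi'+\sum_i\xi_i\chi_i,\qquad
\text{$\xi$ independent of $\Psi'$, with density at most }\prod_i\|\chi_i\|.
\end{equation}

The level $\lambda$ will be distributed according to Lebesgue measure, and $\mu$
denotes the (infinite) law of $\Psi-\lambda$. Thus $\mu(E)$ is the expected
measure of the set of levels for which $E$ holds. \emph{Rescaling at $(x,\rho)$}
means replacing $\Psi-\lambda$ by $\rho^{-H}(\Psi(x+\rho\,\cdot)-\lambda)$. This
preserves the law of $\Psi$, and the rescaled field belongs to $E$ on a set of
$\mu$-measure $\rho^H\mu(E)$.

\subsection{The exponents.}

\begin{theo}\label{geo}
There is $a=a(H)\in(0,1-H]$ such that, under \eqref{cov},
\[
\PP[\text{the streamline through $0$ has diameter at least }R]=R^{-a+o(1)} .
\]
Let $D=2-H-a$ and $\delta>0$. Then w.o.p.\ every arc of streamline
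$\Gamma\subset B_R$ of diameter at least $R$ satisfies
$R^{D-\delta}\le\NN(\Gamma,1)\le R^{D+\delta}$.
\end{theo}

Let $\tau_R$ be the exit time of $X$ from $B_R$. Here is the main result.

\begin{theo}\label{diff}
Assume \eqref{cov}, and let $z=\max\{2-H,\,2+H-D\}$. For $\PP$-almost every $V$,
\[
\lim_{t\to\infty}\frac{\log|X_t|}{\log t}=\frac1z\quad P_0\text{-a.s.},\qquad
\lim_{t\to\infty}\frac{\log E_0|X_t|^p}{\log t}=\frac pz\quad\text{for all }p>0 .
\]
Moreover, for all $\delta,k>0$, all sufficiently large $R$ and all $T>0$,
\begin{equation}\label{tails}
P_0[\tau_R\le R^{z-\delta}]\le R^{-k},\qquad
P_0[\tau_R>T]\le2\exp(-TR^{-z-\delta}).
\end{equation}
\end{theo}

The bounds $0<a\le1-H$ give the following at once.

\begin{cor}
The motion is superdiffusive for every $H\in(0,1)$. The prediction $z=2-H$ is
true for $H\le1/2$ and false for $H\ge2/3$. Since $2H<z<2$, the exponent $1/z$
tends to $1/2$ as $H\to1$, whereas the predicted exponent tends to $1$.
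\end{cor}

\section{Level lines: proof of the upper bound.}\label{upper}

\subsection{Decoupling.}

Two sets are \emph{$M$-separated} if, for some $x$ and $r$, one lies in $B(x,r)$
and the other in $\{x\}\cup\{y:|y-x|\ge Mr\}$.

\begin{lem}\label{dec}
There are $c,C>0$ with the following property. Let $q\in(1,2]$. Suppose that
$S_i$ and $S_j$ are $M_{ij}$-separated for $i\ne j$, and that
$C\sum_{j\neq i}M_{ij}^{-c}\le q-1$ for each $i$. If $F_i\ge0$ is a function of
the increments of $\Psi$ on $S_i$, then
$\EE\prod_iF_i\le\prod_i(\EE F_i^q)^{1/q}$.
\end{lem}

\begin{proof}
By \cite[Theorem 1(i)]{CDP}, this inequality holds for functions of centered
jointly Gaussian vectors whose covariance $T=(T_{ij})$ satisfies
$T\le q\operatorname{diag}(T_{ii})$. It extends to infinite families by
martingale convergence. So let $\alpha,\alpha'$ be finitely supported signed
measures of mass zero on $B_1$ and on $\{0\}\cup\{|y|\ge M\}$, such that
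$\alpha(\Psi)$ and $\alpha'(\Psi)$ have variance one. It suffices to bound by
$CM^{-c}$ their covariance
\[
\iint\alpha(\varphi_{y,r})\,\alpha'(\varphi_{y,r})\,r^{2H-3}\,dy\,dr .
\]
We have $|\alpha(\chi)|,|\alpha'(\chi)|\le\|\chi\|$. Testing against a cutoff of
$\varphi_{y,r}-\varphi_{y,r}(0)$ gives
$|\alpha(\varphi_{y,r})|\le Cr^{-1}1_{|y|\le2r}$ for $r\ge1$. By Cauchy--Schwarz,
the scales $r\ge\sqrt M$ contribute at most $CM^{-(1-H)/2}$. If $M$ is large,
$r<\sqrt M$ and $\alpha(\varphi_{y,r})\ne0$, then
$\alpha'(\varphi_{y,r})=\alpha'(\{0\})\varphi_{y,r}(0)$. A bump of radius $M/2$
shows that $|\alpha'(\{0\})|\le CM^{-H}$. So these scales contribute at most
$CM^{-H}M^{H/2}$.
\end{proof}

\subsection{The arm exponent.}

Let $\Ar(x;r,R)$ be the event that some path $\Gamma$ with
$\osc_\Gamma\Psi<r^H$ crosses $A(x;r,R)$. It implies the same event for every
concentric sub-annulus, and its probability is $p(R/r)$, where
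$p(N)=\PP[\Ar(0;1,N)]$. We also use
\[
\CC(\rho)=\Big\{\min_{\partial B_{2\rho}}\Psi>
\max_{\partial B_\rho}\Psi+2\rho^H\Big\}.
\]
Its probability does not depend on $\rho$, and is positive by a Cameron--Martin
shift.

\begin{lem}\label{expo}
There is $a=a(H)\in(0,1-H]$ such that $p(N)=N^{-a+o(1)}$.
\end{lem}

\begin{proof}
Lemma \ref{dec}, applied to the annuli $A((NM)^j,N(NM)^j)$, gives
$p((NM)^n)\le p(N)^{n/q}$, where $q\to1$ as $M\to\infty$. Since $p$ is
nonincreasing, $a=-\lim\log p(N)/\log N$ exists. It is positive because $\CC(1)$
excludes $\Ar(0;1,2)$. It does not depend on $\Theta(0)$, since a constant factor
in the bound on the oscillation can be absorbed in the inner radius.

On $\CC(N)$, each level $\lambda$ in an interval of length $N^H$ has a level
continuum surrounding $B_N$ in $B_{2N}$. This continuum passes within distance
$1$ of $cN$ points $x\in\Z^2$. They satisfy $\Ar(x;1,N/2)$ and, w.o.p.,
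$|\Psi(x)-\lambda|\le\log N$. Integrating in $\lambda$ gives
$N^2p(N/2)\log N\ge cN^{1+H}$. Hence $a\le1-H$.
\end{proof}

From now on $a$ is this number and $D=2-H-a$.

\begin{lem}\label{count}
Let $\delta,K>0$. Then w.o.p., for every $\lambda$, at most $N^{D+\delta}$ points
$x\in\Z^2\cap B_{KN}$ satisfy both $\Ar(x;1,N)$ and
$|\Psi(x)-\lambda|\le\log N$.
\end{lem}

\begin{proof}
Take $\delta<a$ and distinct lattice points $x_1,\dots,x_n$. For $i\ge2$ put
$d_i=N\wedge\min_{j<i}|x_i-x_j|$. Remove from $[1,d_i/M]$ the intervals
$(|x_i-x_j|/M,\,M|x_i-x_j|)$, $j>i$. The remaining radii define at most $n$
annuli around $x_i$, whose ratios have product at least $d_iM^{-2n}$. Any two of
all these annuli are $M/2$-separated. For $M=M(n,\delta)$ large, Lemmas
\ref{dec} and \ref{expo} bound the probability of $\Ar$ in all of them by
$C\prod_id_i^{-a+\delta}$.

Choose $t_i\in[c_nd_i,d_i/8]$ such that no distance $|x_i-x_j|$ lies in
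$[t_i/2,4t_i]$. Let $\chi_i$ be a bump equal to $1$ on $B(x_i,t_i)$ and supported
in $B(x_i,2t_i)$. For $M$ large, each $\chi_i$ is constant on each annulus, so
the events above depend only on $\Psi'$ in \eqref{CM}. Moreover $\chi_i(x_i)=1$,
and $\chi_i(x_j)=0$ for $j<i$. Given $\Psi'$, the probability that
$|\Psi(x_i)-\Psi(x_1)|\le2\log N$ for all $i$ is therefore at most
$\prod_iCd_i^{-H}\log N$.

Sum over $x_n,\dots,x_1$, using $a+H\le1$. The expected number of $n$-tuples that
satisfy the conditions of the lemma with a common $\lambda$ is at most
$CN^{2+(n-1)(D+2\delta)}$. So the count exceeds $N^{D+3\delta}$ for some
$\lambda$ with probability at most $CN^{2-n\delta}$, where $n$ and $\delta$ are
arbitrary.
\end{proof}

The range of $\Psi$ on $B_N$ has length at most $N^H\log N$ w.o.p. Applying
Lemma \ref{count} to integer levels and rescaling gives the upper bound.

\begin{prop}\label{up}
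Let $\delta,c_0>0$. Consider the paths $\Gamma\subset B_1$ of diameter at least
$c_0$ with $\osc_\Gamma\Psi<N^{-H}$. Then w.o.p.\ each of them has
$\NN(\Gamma,1/N)\le N^{D+\delta}$, and their union $S$ has
$\NN(S,1/N)\le N^{D+H+\delta}$.
\end{prop}

\section{Level lines: proof of the lower bound.}\label{lower}

The aim of this section is the following converse.

\begin{prop}\label{low}
For each $\delta>0$ there is $b\ge1$ such that, for each $c_0>0$, w.o.p.\ every
path $\Gamma\subset B_1$ of diameter at least $c_0$ with
$\osc_\Gamma\Psi<N^{-b}$ has $\NN(\Gamma,1/N)\ge N^{D-\delta}$.
\end{prop}

Let $f=f_\eps$ be the convolution of $\Psi$ with a standard mollifier supported
in $B_\eps$, and let $f_0=\Psi$. When $\eps>0$, we discard null sets of levels,
so that $\{f=\lambda\}$ consists of smooth curves transversal to the circles
under consideration. Constants do not depend on $\eps$. In this section H\"older
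seminorms have exponent $H/2$.

\subsection{Crossing components and their shadows.}

Let $n$ be the number of components of $\{f>\lambda\}\cap B_4$, other than $B_4$
itself, that meet both $B_1$ and $\partial B_4$.

\begin{lem}\label{clusters}
For $\eps\in[0,1]$ we have $\int n\,d\mu\le C$. For $\eps<1/10$ and $\eta<1$, the
event that one of these components contains no disc of radius $\eta$ has
$\mu$-measure at most $C\eta^{H/4}$.
\end{lem}

\begin{proof}
Write $I(\eps)=\int n\,d\mu$, and let $Z$ be the H\"older seminorm of $\Psi$ on
$B_5$. Only levels in the range of $f$ on $B_4$ contribute, and this range has
length at most $CZ$. Since $n\le1+\#\{x\in\partial B_2:f(x)=\lambda\}$, we have
$I(\eps)\le C$ for $\eps\in[1/10,1]$.

Let $\eps<1/10$, and define $n'$ like $n$ with $B_2$ in place of $B_4$. Covering
$\partial B_{3/2}$ by discs of radius $1/10$ and rescaling gives
$\int n'\,d\mu\le CI(10\eps)+C$. Take $\chi\ge0$ in $C_c^\infty$ whose
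mollification vanishes on $B_2$ and equals $1$ on $\partial B_3$, and write
$\Psi=\Psi'+\xi\chi$. Given $\Psi'$ and $\lambda$, each component $U$ counted by
$n'$ is determined. It is joined to $\partial B_4$ in $\{f>\lambda\}$ exactly
when $\xi$ exceeds a threshold $s(U)\in[-\infty,\infty]$. Call $U$
\emph{marginal} if $s(U)<\xi\le s(U)+h$. The conditional expected number of
marginal components is at most $Chn'$.

A component counted by $n$ that contains no marginal one contains either $B_2$,
or a point of $\partial B_3$ at which $f>\lambda+h$. So it contains a disc of
radius $1\wedge(h/Z)^{2/H}$. There are at most $C(1+Z/h)^{4/H}$ such components.
A small fixed $h$ gives $I(\eps)\le\frac12I(10\eps)+C$, so $I$ is bounded on
$(0,1]$.

For $\eps=0$, each pair of rational points is connected in
$\{\Psi>\lambda\}\cap B_4$ exactly when $\lambda$ is below some value. Apart from
these countably many levels and $\min_{B_4}\Psi$, we have
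$n(\Psi)\le\liminf_{\eps\to0}n(f_\eps)$, and Fatou's lemma applies. Finally, take
$h=\eta^{H/4}$. A component without a disc of radius $\eta$ then requires a
marginal component or $Z>\eta^{-H/4}$.
\end{proof}

By the same covering, the number of components of $\{f\neq\lambda\}\cap A$ that
cross a fixed annulus $A$ has bounded $\mu$-integral over the levels in the range
of $f$ on $A$. For $\eps>0$ this number dominates the number of level arcs
crossing $A$, since each sector between two consecutive arcs contains a crossing
component.

Let $\Gamma:[0,1]\to\{f>\lambda'\}$ be a path. A \emph{shadow} of $\Gamma$ is a
path $P:[0,1]\to\{f>\lambda+h\}$ with $\sup|P-\Gamma|\le\rho$, each end of which
is joined to the corresponding end of $\Gamma$ by a path in $\{f>\lambda'\}$ of
diameter at most $\rho$. The level $\lambda$ is \emph{$(\rho,h)$-stable} if, for
both $\lambda'=\lambda$ and $\lambda'=\lambda-h$, every path of diameter at least
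$\rho$ in $A(1,4)\cap\{f>\lambda'\}$ has a shadow, and if the same holds for
$(-f,-\lambda)$. This depends only on $f-\lambda$ within distance $\rho$ of
$A(1,4)$.

\begin{lem}\label{shadow}
If $\rho,h\in(0,1)$ and $0\le\eps<\rho/1000$, then
$\mu(\lambda\text{ is not $(\rho,h)$-stable})\le C\rho^{-2}h^{H/20}$.
\end{lem}

\begin{proof}
Let $r=\rho/100$, $\eta=h^{1/5}$ and $\mathcal G=\eta r\Z^2$. For each
$y\in r\Z^2\cap B_5$ we exclude two kinds of levels. The first are those for
which some component of $\{f>\lambda'\}\cap B(y,4r)$ meets $B(y,r)$ and
$\partial B(y,4r)$ but not $\mathcal G$. They have $\mu$-measure at most
$C\eta^{H/4}$. The second are those for which two points of $\mathcal G$,
possibly equal, are connected in $\{f>\lambda-h\}\cap B(y,12r)$ but not in
$\{f>\lambda+h\}\cap B(y,12r)$. Each pair excludes an interval of length $2h$, so
these have measure at most $Ch\eta^{-4}$.

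Let $\lambda$ be a remaining level. Put $s_0=0$, and let $s_{j+1}$ be the first
time after $s_j$ at which $\Gamma$ is at distance $5r$ from $\Gamma(s_j)$. Let
$s_m$ be the last of these times, and let $y_j\in r\Z^2$ be nearest to
$\Gamma(s_j)$. For $j<m$, the point $\Gamma(s_j)$ is joined to some
$g_j\in\mathcal G$ in $\{f>\lambda'\}\cap B(y_j,4r)$. Then $g_j$ and $g_{j+1}$ are
connected in $\{f>\lambda'\}\cap B(y_j,12r)$, hence in
$\{f>\lambda+h\}\cap B(y_j,12r)$. Concatenating these connections gives a shadow.
The same argument applies to $(-f,-\lambda)$.
\end{proof}

\subsection{Regular scales.}

The \emph{inner field} $\Psi^{x,\rho}$ is the integral of
$\varphi_{y,r}\,r^{H-3/2}\,\mathcal W(dy,dr)$ over $\{|y-x|+r<\rho/2\}$. It
vanishes outside $B(x,\rho/2)$. The \emph{outer field} $\Psi-\Psi^{x,\rho}$ is
independent of it, and is smooth on $B(x,\rho/4)$, where only scales
$r\ge\rho/8$ contribute. After rescaling at $(x,\rho)$, let $Z(x,\rho)$ be the
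sum of the H\"older seminorms of both fields on $B_5$ and of the suprema on
$B_{1/4}$ of the first two derivatives of the outer field.

For an integer $m$, choose $h_m>0$ such that the bound in Lemma \ref{shadow} for
$(\frac1{100m},h_m)$ is at most $1/m$. We say that $(x,\rho)$ is
\emph{$m$-regular} if $Z(x,\rho)+Z(x,32\rho)\le m$ and, after rescaling at
$(x,\rho)$,
\begin{equation}\label{reg}
\begin{array}{c}
\text{at most $m$ components of $\{f\ne\lambda\}\cap A(2,3)$ cross $A(2,3)$,}\\
\text{and $\lambda$ is $(\frac1{100m},h_m)$-stable.}
\end{array}
\end{equation}

\begin{lem}\label{regular}
There is a power of two $M_0$ such that for every $K$ there is $m$ with the
following property. If $\rho_1,\dots,\rho_n$ are consecutive powers of $M_0$ and
$\eps\ge0$ is small enough, then
\[
\mu\big(|\lambda-\Psi(x)|\le T,\ \text{no $(x,\rho_j)$ is $m$-regular}\big)
\le4Te^{-Kn}.
\]
\end{lem}

\begin{proof}
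Take $x=0$, and fix $\lambda=\Psi(0)+s$. Split the noise into the shells
$2^{-i-1}\le|y|+r<2^{-i}$. The corresponding fields are independent and, after
rescaling at $(0,2^{-i})$, identically distributed, supported in $B_1$ and smooth
on $B_{1/4}$. Let $Y_i$ be the H\"older seminorm of the $i$-th rescaled field plus
its $C^2(B_{1/4})$ norm. Then $Z(0,2^{-j})\le C\sum_i2^{-c|i-j|}Y_i$, with
$c=\min(H/2,1-H)$. Since the $Y_i$ have Gaussian tails,
\[
\EE\exp\sum_j\big(Z(0,\rho_j)+Z(0,32\rho_j)\big)\le e^{Cn}.
\]
So the condition on $Z$ fails at $n/2$ or more scales with probability at most
$e^{Cn-mn/2}$.

Condition \eqref{reg} at scale $\rho_j$ depends on the increments of $\Psi$ on
$\{0\}\cup A(\rho_j/2,5\rho_j)$. Use \eqref{CM} with a bump at the origin,
supported in $B_{\rho_j/4}$. Given the increments on the annulus, the rescaled
level has a bounded density. So \eqref{reg} fails with probability at most $C/m$.
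By Lemma \ref{dec} with $q=2$, which fixes $M_0$, it fails at $n/2$ or more
scales with probability at most $2^n(C/m)^{n/4}$. Take $m$ large and integrate
over $|s|\le T$.
\end{proof}

\subsection{Construction of a long piece.}

\begin{lem}\label{two}
The event that $\{\Psi>\lambda\}$ and $\{\Psi<\lambda\}$ both cross $A(1,N)$ has
$\mu$-measure at least $N^{-a+o(1)}$.
\end{lem}

\begin{proof}
Let $r=N^\kappa$. Put $\lambda_+=\sup_\Gamma\min_\Gamma\Psi$ and
$\lambda_-=\inf_\Gamma\max_\Gamma\Psi$, over the paths crossing $A(r,N)$. Both
sets cross $A(r,N)$ when $\lambda_-<\lambda<\lambda_+$. If $\Ar(0;1,N)$ holds,
$\lambda_+-\lambda_-<1$ and $\osc_{B_1}\Psi\le\log N$, then
\[
E=\Ar(0;r,N)\cap\{|\lambda_+-\Psi(0)|\le2\log N\}
\]
holds. By \eqref{CM} with a bump supported in $B_{r/2}$, we have
$\PP[E]\le Cr^{-H}p(N/r)\log N$. Lemma \ref{dec} gives
\[
\PP[E\cap\Ar(0;1,r/M)]\le N^{-(a+\kappa H)/q+o(1)},
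\]
which is $o(p(N))$ for a large fixed $M$. Hence
$\PP[\lambda_+-\lambda_-\ge1]\ge p(N)/2$. Rescale at $(0,r)$ and let
$\kappa\to0$.
\end{proof}

A continuous function $F$ has a \emph{comb} with parameters $(n,\ell,w,\eta)$ if
there are compact path-connected sets $C_\pm\subset B_{3/32}\cap\{\pm F>\eta\}$
with three properties:
\begin{itemize}
\item both meet $\partial B_{3/32}$;
\item their parts in $A(1/16,3/32)$ are at distance at least $w$ from each other;
\item there are at least $n$ segments in $B_{1/16}$, at mutual distances at least
$\ell$, each joining $C_+$ to $C_-$.
\end{itemize}

\begin{lem}\label{comb}
Let $\kappa\in(0,1/10)$ and $m_1>0$. There are $c,w,m_2>0$, and for each small
$\ell$ a number $\eta>0$, such that the following holds whenever
$\|g\|_{C^2(B_{1/4})}\le m_1$. With probability at least $c\ell^{10\kappa}$, the
inner field $\Psi^{0,1}$ has H\"older seminorm at most $m_2$, and $\Psi^{0,1}+g$
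has a comb with parameters $(\ell^{-D+4\kappa},\ell,w,\eta)$.
\end{lem}

\begin{proof}
{\bf Step 1. Many points with two arms.}
Here $\eps=0$. Let $Y$ be the number of $y\in4\ell\Z^2\cap B_{\ell^\kappa}$ such
that both $\{\Psi>\lambda\}$ and $\{\Psi<\lambda\}$ cross $A(y;\ell,2)$. Lemma
\ref{two} gives $\int Y\,d\mu\ge\ell^{2\kappa-2+H+a+o(1)}=\ell^{-D+2\kappa+o(1)}$.
For such a point $y$, no circuit around the annulus avoids $\{\Psi=\lambda\}$, so
a level continuum joins its two circles. By Lemma \ref{count}, w.o.p.\ we have
$Y\le\ell^{-D-\kappa}$ for all $\lambda$. Also, w.o.p., $Y=0$ unless
$|\lambda-\Psi(0)|\le1$. Therefore
\[
\mu\big(Y\ge\ell^{-D+3\kappa},\ |\lambda-\Psi(0)|\le1\big)\ge\ell^{4\kappa}.
\]
Apply Lemma \ref{regular}, with $K$ large, to the powers of $M_0$ in
$[2\ell^\kappa,1/32]$. For one deterministic such $\rho$, the part of this event
on which $(0,\rho)$ is $m$-regular has $\mu$-measure at least $\ell^{5\kappa}$.

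{\bf Step 2. The comb.}
On this event, rescale at $(0,\rho)$. Each of the $Y$ positive arms starts in
$B_1$, and we stop it on $\partial B_4$. Replace each of its excursions from
$B_1$ that reaches $\partial B_2$ by a shadow, attached by the joining paths.
Stop the resulting path on $\partial B_3$. It lies in $\{\Psi>\lambda\}$, and its
part in $A(2,3)$ lies in $\{\Psi>\lambda+h_m\}$. Treat the negative arms in the
same way.

Cut $\partial B_3$ into a bounded number of arcs on which $\Psi$ oscillates by
less than $h_m/2$. For $cY$ of the points, the positive paths end in a common
arc, and so do the negative paths. Let $C_\pm$ be the union of these paths and of
the corresponding arc. In $A(2,3)$ we have $\pm(\Psi-\lambda)>h_m/2$ on $C_\pm$,
so the H\"older bound keeps the two sets apart. For the segments, take those
joining the starting points of the two arms of each selected point. Since
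$32\rho\le1$, the field rescaled at $(0,32\rho)$ has a comb with the stated
parameters and some positive margin, and satisfies $Z(0,1)\le m$, on a set of
$\mu$-measure at least $\ell^{5\kappa}$.

{\bf Step 3. Changing the outer field.}
Given the outer field, the levels in this set lie in an interval of length $Cm$.
By independence and Fubini's theorem, there is a deterministic $g_0$ with
$\|g_0\|_{C^2(B_{1/4})}\le Cm$ for which the conclusion holds with probability
$c\ell^{5\kappa}$, with $m$ in place of $m_2$ and some $\eta>0$.

On $B_{1/8}$, the inner field contains as an independent summand the stationary
field made of all scales $r<1/8$. The spectral density of the latter is a
multiple of
$\int_0^{1/8}r^{2H+1}|\hat\varphi(rk)|^2dr\ge c(1+|k|)^{-2-2H}$. Hence the
Cameron--Martin space of $\Psi^{0,1}$ has an element of bounded norm, and so of
bounded H\"older seminorm, that equals $g-g_0$ on $B_{1/8}$. By Cauchy--Schwarz,
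such a shift turns a probability $\pi$ into at least $c\pi^2$.
\end{proof}

\subsection{Attaching the long piece.}

\begin{lem}\label{pattern}
Let $\delta\in(0,1)$. Let $E$ be the event that some arc $\Gamma$ of
$\{f=\lambda\}$ crosses $A(2,3)$ and has $\NN(\Gamma,1/N)<N^{D-\delta}$. If $N$ is
large and $0<\eps<\eps(N)$, then $\mu(E)\le CN^{-\delta/16}$.
\end{lem}

\begin{proof}
Call an arc \emph{short} if $\NN(\cdot,1/N)<N^{D-\delta}$. Put
$\rho_*=N^{-\delta/4}$, $\ell=1/(N\rho_*)$ and $\kappa=\delta/320$. Then
$\ell^{-D+4\kappa}\ge N^{D-\delta}$ and $\ell^{-10\kappa}\le\rho_*^{-1/8}$. A
\emph{site} is a pair $i=(x,\rho)$, where $x\in\rho_*\Z^2\cap A(2.4,2.6)$ and
$\rho$ is a power of $M_0$ in $[\rho_*,\rho_*^{3/4}]$.

{\bf Step 1. Two families of events.}
Use Lemma \ref{regular} with $T=1/\rho_*$ and $K$ large. Outside a subset of $E$
of $\mu$-measure at most $\rho_*$, every center $x$ belongs to an $m$-regular
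site. Let $O_i$ be the event that
\begin{itemize}
\item a short level arc $\Gamma$ in $A(2,3)$ starts on $\partial B_2$ and ends at
its first visit to $B(x,\rho)$;
\item condition \eqref{reg} holds at $i$, and the outer field contributes at most
$m$ to $Z(x,\rho)$.
\end{itemize}
This event does not depend on the inner field $\Psi^{x,\rho}$. A crossing of
$A(2,3)$ passes within $\rho_*$ of $c/\rho_*$ centers, so
\begin{equation}\label{sumO}
\mu(E)\le\rho_*+C\rho_*\sum_i\mu(O_i).
\end{equation}
Let $F_i$ be the event that some level arc in $A(2,3)$, followed from
$\partial B_2$, first ceases to be short at a point of $B(x,4\rho)$. Each level
arc crossing $A(2,2.3)$ determines at most one such point, and a point lies in
$B(x,4\rho)$ for at most $C\rho_*^{-1/2}$ sites. By the remark after Lemma
\ref{clusters},
\begin{equation}\label{sumF}
\sum_i\mu(F_i)\le C\rho_*^{-1/2}.
\end{equation}
There are at most $\rho_*^{-3}$ sites. So the lemma follows from \eqref{sumO},
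\eqref{sumF} and the inequality
\begin{equation}\label{glue}
\mu(O_i)\le C\rho_*^{-1/4}\mu(F_i)+C\rho_*^4 ,
\end{equation}
which it suffices to prove after rescaling at $i$.

{\bf Step 2. Inserting a comb.}
Condition on the outer field and on $\lambda$, on $O_i$. Their difference $g$ has
bounded norm in $C^2(B_{1/4})$, since $f$ takes the value $\lambda$ on
$\partial B_1$. By Lemma \ref{comb}, on a subset of $O_i$ of measure at least
$c\rho_*^{1/8}\mu(O_i)$, the field $\Psi-\lambda$ has a comb and has bounded
H\"older seminorm on $B_5$. For $\eps$ small, $\pm(f-\lambda)>0$ on $C_\pm$.

We claim that there is a finite family of functions $\chi\in C_c^\infty$,
independent of $N$ and $\eps$, such that on this subset
$\Psi+\chi-\lambda\in F_i$ for one of them. This implies \eqref{glue}. Indeed, the
levels in $F_i$ lie in an interval of length $\osc_{B_5}\Psi$. Splitting
according to whether the Cameron--Martin density exceeds $\rho_*^{-1/8}$ gives
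\[
\mu(\Psi+\chi-\lambda\in F_i)\le\rho_*^{-1/8}\mu(F_i)+C\rho_*^5 .
\]

{\bf Step 3. Proof of the claim.}
In the rescaled picture, $\Gamma$ starts outside $B_4$ and ends on
$\partial B_1$. By \eqref{reg}, at most $m$ components of $\Gamma\cap B_3$ meet
$B_2$. Put $\theta=1/(20m)$. One of the $5m$ intervals $[s,s+4\theta]$ that tile
$[1,2]$ contains none of the distances from these components to $0$. Let $\alpha$
be the first component that meets $B_{s+4\theta}$, and let $y\in\partial B_3$ be
its starting point. Then $\alpha$ reaches $B_s$, and $\Gamma$ avoids
$B_{s+4\theta}$ before $y$.

Follow $\alpha$ from $y$ to $\partial B_{s+\theta/2}$, and push it slightly to
each side. This gives paths in $\{\pm(f-\lambda)>0\}$. Let $P_\pm$ be their
shadows, stopped on $\partial B_{s+\theta}$, and extended by the joining paths so
as to start from the two sides of $\Gamma$ at $y$. They lie in $B_4$. In $B_2$
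they satisfy $\pm(f-\lambda)>h_m$, so there they are a fixed distance apart.

Join the end of $P_\pm$ to a point of $C_\pm\cap\partial B_{3/32}$ by a path
$Q_\pm$ in $A(3/32,s+\theta)$, radial near both ends, with angle affine in the
radius in between. With a suitable choice of windings, the parts in $A(1/16,2)$
of the two connected sets $K_\pm=P_\pm\cup Q_\pm\cup C_\pm$ are a fixed distance
apart. Cover neighborhoods of these parts by two disjoint unions of squares of a
fixed fine grid, and take a smooth function equal to $\pm1$ on these unions.
Multiply it by a radial cutoff that equals $1$ near $A(3/32,s+\theta)$ and is
supported in $A(0.08,s+3\theta)$, and by a fixed constant larger than
$\sup_{B_2}|f-\lambda|$. Call the result $\chi$. Only finitely many functions
arise in this way.

Let $f'$ be the mollification of $\Psi+\chi$. Then $\pm(f'-\lambda)>0$ on
$K_\pm\setminus\{y\}$, and $\Gamma$ up to $y$ is still a level arc. The component
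of $\{f'=\lambda\}\cap B_4$ through $y$ is therefore an arc that cuts $B_4$ in
two, with $K_+$ on one side and $K_-$ on the other. So it meets every segment of
the comb. It does so after $y$, because its part before $y$ avoids
$B_{s+4\theta}$. In the original units these segments are at mutual distances at
least $\ell\rho\ge1/N$. Thus the level arc is short at $y$, and ceases to be short
before it leaves $B_4$. This is the event $F_i$.
\end{proof}

\subsection{Conclusion.}

\begin{proof}[Proof of Proposition \ref{low}]
Let $S_N$ be the set of levels $\lambda$ such that some path $\Gamma$ crossing
$A(1,4)$ has $\sup_\Gamma|\Psi-\lambda|<N^{-b}$ and
$\NN(\Gamma,\frac1{2N})<N^{D-\delta}$. Suppose that $\lambda\in S_N$ is
$(\frac1{4N},2N^{-b})$-stable and that $|f-\Psi|<N^{-b}$ on $B_4$. Then $\Gamma$
has shadows $P_\pm$ in $\{\pm(f-\lambda)>0\}$. The function
\[
(s,t)\mapsto f\big((1-t)P_+(s)+tP_-(s)\big)-\lambda
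\]
has opposite signs on the sides $t=0$ and $t=1$ of the unit square. So it
vanishes on a continuum joining the other two sides. This yields a level arc of
$f$ that crosses $A(2,3)$ and stays within $\frac1{4N}$ of $\Gamma$, and is
therefore short. Fix $b$ large and let $\eps\to0$ in Lemmas \ref{shadow} and
\ref{pattern}. We get $\EE|S_N|\le CN^{-\delta/16}$. Since
$|S_N|\le2+\osc_{B_4}\Psi$, it follows that $(\EE|S_N|^2)^{1/2}\le CN^{-c_1}$ for
some $c_1=c_1(\delta)>0$.

Now fix $k$, and take $r=r(k,c_0)$ small. A path in $B_1$ of diameter at least
$c_0$ contains crossings of $k$ annuli $A(y_j;r,4r)$, with centers in $r\Z^2$ at
mutual distances at least $c_0/(2k)$. The number of choices for the centers does
not depend on $N$. Let $S^j$ be the set of levels that belong to $S_{rN/2}$ after
rescaling at $(y_j,r)$. If the path has oscillation less than $N^{-b-1}$ and
$\NN(\cdot,1/N)<N^{D-2\delta}$, then $\bigcap_jS^j$ contains an interval of length
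$N^{-b-1}$. Apply \eqref{CM} with bumps $\chi_2,\dots,\chi_k$, where $\chi_j$
equals $1$ on the $j$-th annulus and $0$ on the others. The variable $\xi_j$ only
translates $S^j$. With Lemma \ref{dec}, this gives
\[
\EE\Big|\bigcap_jS^j\Big|\le C\,\EE\prod_j|S^j|\le CN^{-c_1k}.
\]
So such a path exists with probability at most $CN^{b+1-c_1k}$. Since $k$ is
arbitrary, the proposition holds for $2\delta$, with $b+1$ in place of $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geo}]
By \eqref{logs}, $\Psi$ oscillates by at most $C\log R$ on each streamline in
$B_{2R}$. Apply Proposition \ref{up} after rescaling at $(0,2R)$, with
$N=R(\log R)^{-2/H}$. This gives the upper bound on $\NN(\Gamma,1)$. It also shows
that w.o.p.
\begin{equation}\label{area}
\text{the arcs of streamlines in $B_{2R}$ of diameter $\ge R/2$ cover an area}
\le R^{D+H+\delta}.
\end{equation}

For the lower bound we iterate over scales, as in \cite{AB}. Let
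$N=R^{\delta H/(2b)}$. Then w.o.p.\ Proposition \ref{low} holds after rescaling at
all $(x,2r)$ with $x\in\Z^2\cap B_{2R}$ and $r=RN^{-j}\ge R^\delta$. It applies to
streamlines, since $r^HN^{-b}\ge R^{\delta H/2}$. So an arc of diameter $r$
contains $cN^{D-\delta}$ arcs of diameter $r/N$ at mutual distances at least
$r/N$. A bounded number of steps gives
$\NN(\Gamma,1)\ge cR^{(1-\delta)(D-\delta)}$.

On $\CC(R)$, and under \eqref{logs}, almost every level in an interval of length
$R^H$ carries a closed streamline surrounding $B_R$ in $B_{2R}$. By the coarea
formula and the lower bound just proved, w.o.p.\ these streamlines cover an area
at least $R^{D+H-\delta}$. Together with \eqref{area} and the stationarity of $V$,
this gives the probability $R^{D+H-2+o(1)}=R^{-a+o(1)}$.
\end{proof}

\section{Oscillation of solutions.}\label{oscil}

Let $L=\frac12\Delta+V\cdot\nabla$ and $L^*=\frac12\Delta-V\cdot\nabla$. Put
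\[
\zeta=2-z=\min\{H,\,D-H\}\in(0,1).
\]

\begin{prop}\label{resist}
Let $0<\zeta'<\zeta$ and $\delta>0$. Then w.o.p., for every disc
$B(x,4r)\subset B_R$ and every solution of $Lu=0$ or $L^*u=0$ in it,
\begin{equation}\label{res}
\big(\osc_{B(x,r)}u\big)^2\le R^\delta r^{-\zeta'}\int_{B(x,4r)}|\nabla u|^2 .
\end{equation}
\end{prop}

We need a form of Young's estimate \cite{Y}.

\begin{lem}\label{young}
On a segment $S$, let $u$ be $C^1$ and let $|g(y)-g(y')|\le K|y-y'|^H$. Let
$[y_k,y_k']$ be non-overlapping subsegments of length at most $l$, and let
$0<l_0\le l$. Then
\[
\sum_k\Big|\int_{y_k}^{y_k'}(g-g(y_k))\,du\Big|\le CK\Big(
\sum_{l_0\le\eps\le l}\eps^H\sum_{|I|=\eps}\osc_{I\cap S}u
+l_0^H\int_S|u'|\Big),
\]
where $\eps$ runs over the powers of two and $I$ over the dyadic intervals.
\end{lem}

\begin{proof}
Approximate $g$ by step functions on dyadic intervals. On the $k$-th subsegment,
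this writes $g-g(y_k)$ as a remainder bounded by $CKl_0^H$, plus one term for each
dyadic $\eps$ between $l_0$ and $|y_k'-y_k|$. That term is bounded by $CK\eps^H$
and is constant on each $I$ of length $\eps$. Integrate each term. To conclude,
note that such an $I$ meets at most four subsegments of length at least $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{resist}]
{\bf Step 1. The induction.}
Let $\delta_1=(\zeta-\zeta')/4$, and let $b=b(\delta_1)$ be given by Proposition
\ref{low}. Define $N$, a small power of $R$, by
\[
\eps_1=N^{-(b+1)/H},\qquad\eps_2=\eps_1^{10/H},\qquad\sigma=\eps_1^4\eps_2,
\qquad\sigma^2=R^{-\delta}.
\]
We work on the event, of overwhelming probability, on which \eqref{logs} holds
and Propositions \ref{up} and \ref{low} hold with parameters $N,\delta_1$ after
rescaling at every $(x,2^j)$ with $x\in\Z^2\cap B_{2R}$ and $1\le2^j\le4R$. The
constant $c_0$ is fixed by Step 3.

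By the maximum principle,
$\osc_{B(x,r)}u\le\int_{\partial B(x,\rho)}|\nabla u|$ for $r\le\rho\le2r$. Hence
\begin{equation}\label{leb}
\big(\osc_{B(x,r)}u\big)^2\le C\int_{B(x,2r)}|\nabla u|^2 .
\end{equation}
This proves \eqref{res} for $r\le R^\delta$, if $R$ is large. Now let
$r>R^\delta$. Suppose that \eqref{res} holds for all radii up to $r/2$ and fails
for $u$ on $B(x,r)$. The two equations are treated alike, so assume $Lu=0$.

Rescale at $(x,r)$, keeping the names $\psi,\Psi$, and normalize $u$ so that
$u(B_1)=[0,1]$. With $\nu=r^{-H}/2$,
\[
\nu\Delta u+\nabla^\perp\psi\cdot\nabla u=0\ \text{ in }B_4,\qquad
e:=\int_{B_4}|\nabla u|^2<\sigma^2r^{\zeta'} .
\]
Let $\mathcal Q_\eps$ be the set of squares of the grid $\eps\Z^2$ that meet
$[-2,2]^2$. Let $\omega(Q)$ be the oscillation of $u$ on the square concentric
with $Q$ and three times as large. The induction hypothesis gives
\begin{equation}\label{hyp}
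\sum_{Q\in\mathcal Q_\eps}\omega(Q)^2\le C\eps^{-\zeta'},\qquad0<\eps\le1/100 .
\end{equation}
We shall contradict this for $\eps=1/N$.

{\bf Step 2. The conjugate function.}
The equation says that $\psi\nabla u+\nu\nabla^\perp u$ is a gradient, which we
call $\nabla v$. Apply Lemma \ref{young} on the horizontal and vertical segments
across $[-2,2]^2$, with $g=\psi$, $l=\eps_2$ and $l_0=1/r$. Integrate its right
side, plus $\nu\int_S|\nabla u|$, over the position of the segment. By
\eqref{hyp}, Cauchy--Schwarz and $\zeta'<H$, the result is at most
\[
C\log R\,\Big(\sum_{\eps\le\eps_2}\eps^{H-\zeta'/2}+r^{-H}e^{1/2}\Big)
\le C\eps_1^5\log R .
\]
So some translate of the grid of mesh $\eps_1$, restricted to $[-2,2]^2$, has the
following property. For any non-overlapping subsegments $[y_k,y_k']$ of one of its
edges, each of length at most $\eps_2$,
\begin{equation}\label{err}
\sum_k\big|v(y_k')-v(y_k)-\psi(y_k)\big(u(y_k')-u(y_k)\big)\big|
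\le C\eps_1^4\log R .
\end{equation}

{\bf Step 3. Separating curves.}
By the maximum principle, a path in $\{u<1/8\}$ crosses $A(1,4/3)$. It meets
$c/\eps$ squares of $\mathcal Q_\eps$, while at most $C\eps^{-\zeta'}$ squares
have $\omega(Q)>1/8$. Since $\zeta'<1$, there is a disc $B(p,\eps_0)\subset B_{3/2}$
of constant radius on which $u<1/4$. In the same way, $u>3/4$ on a disc
$B(q,\eps_0)\subset B_{3/2}$.

We consider only those $t\in(1/4,3/4)$ that are regular values of $u$ on $B_3$
and on $\partial B_3$, and are not values of $u$ at vertices of the grid. By the
maximum principle, $\{u=t\}\cap B_3$ contains no loop. Exactly one of the level
arcs bounding the component of $p$ in $\{u<t\}\cap B_3$ separates $p$ from $q$.
Call it $\gamma_t$, and let $\Omega_t$ be its side containing $p$. For $t<t'$ the
arcs are disjoint and $\gamma_t\subset\Omega_{t'}$. Hence
$\Omega_t\subset\Omega_{t'}$.

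Color the vertices of the grid according to whether they lie in $\Omega_t$. The
coloring changes at most $C\eps_1^{-2}$ times as $t$ increases. So the maximal
intervals $J$ on which it is constant, and which have length at least $\eps_1^3$,
have total length at least $1/4$.

For such an interval $J$, the bicolored edges separate the vertices of
$B(p,\eps_0)$ from those of $B(q,\eps_0)$. A minimal separating subset is dual to
a path or a circuit. Let $\Gamma_J$ be the polygon through the midpoints of its
edges. It has diameter at least $c\eps_0$, because the two discs are joined by two
lattice paths that stay $c\eps_0$ apart. Every bicolored edge meets $\gamma_t$ for
all $t\in J$.

{\bf Step 4. The stream function is nearly constant on $\Gamma_J$.}
Along $\gamma_t$ we have $|dv|=\nu|\nabla u|\,ds$. By the coarea formula,
$\int\osc_{\gamma_t}v\,dt\le\nu e\le\sigma^2$. Cut $J$ into intervals of length
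$\sigma$, discarding the remainder. In the $j$-th one, choose $t_j$ with
$\osc_{\gamma_{t_j}}v\le2\sigma$.

Let $I^1,I^2$ be bicolored edges, each oriented from its end in $\Omega_t$. Let
$y_j^i$ be the first point of $I^i$ on $\gamma_{t_j}$. Since the $\Omega_t$ are
nested, $y_j^i$ moves monotonically along $I^i$ as $j$ increases. Cut both edges
into pieces of length at most $\eps_2$. Split the indices into maximal runs
$\{j,\dots,j'\}$ during which neither point changes piece. There are at most
$2/\eps_2$ runs, so
\[
\Sigma:=\sum_{\rm runs}(t_{j'}-t_j)\ge|J|-C\sigma/\eps_2\ge\eps_1^3/2 .
\]
Let $\psi^i$ be the value of $\psi$ at the midpoint of $I^i$. By \eqref{err} and
\eqref{logs},
\[
\Big|\sum_{\rm runs}\big(v(y_{j'}^i)-v(y_j^i)\big)-\psi^i\,\Sigma\Big|
\le C(\eps_1^4+\eps_1^H\Sigma)\log R .
\]
The points $y_j^1$ and $y_j^2$ lie on the same curve $\gamma_{t_j}$. So the sums
for $i=1$ and $i=2$ differ by at most $C\sigma/\eps_2=C\eps_1^4$. Dividing by
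$\Sigma$, we get $|\psi^1-\psi^2|\le C\eps_1^H\log R$. With \eqref{logs} again,
\[
\osc_{\Gamma_J}\Psi\le C(\eps_1^H+r^{-H})\log R=o(N^{-b}).
\]

{\bf Step 5. Conclusion.}
By Proposition \ref{low}, each $\Gamma_J$ meets at least $cN^{D-\delta_1}$ squares
of $\mathcal Q_{1/N}$. By Proposition \ref{up}, all of them together meet at most
$CN^{D+H+\delta_1}$ squares. If $\Gamma_J$ meets $Q$, then $u$ takes almost every
value of $J$ on the enlarged square. Thus
$\omega(Q)\ge\sum_{J:\,\Gamma_J\cap Q\ne\emptyset}|J|$. By Cauchy--Schwarz,
\[
\sum_{Q\in\mathcal Q_{1/N}}\omega(Q)^2\ge
c\,\frac{N^{2(D-\delta_1)}}{N^{D+H+\delta_1}}\ge cN^{\zeta'+\delta_1}.
\]
For large $R$ this contradicts \eqref{hyp}.
\end{proof}

\section{Proof of the displacement exponent.}\label{displ}

By the Borel--Cantelli lemma and \eqref{leb}, almost every field has the
following properties. The bounds \eqref{logs} and \eqref{area} hold for all large
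$R$. The estimate \eqref{res} holds with $\Lambda r^{-\zeta}$ in place of
$R^\delta r^{-\zeta'}$, where $\Lambda=R^{o(1)}$. Finally, for a fixed large $M$
and all $\delta,k$,
\begin{equation}\label{many}
\text{for large $R$, $\CC(\rho)$ holds for at least $k$ powers $\rho$ of $M$ in }
[R^{1-\delta},R/8].
\end{equation}
Indeed, by Lemma \ref{dec}, the probability that fewer than $k$ of $n$ consecutive
events $\CC(M^j)$ occur is at most $C_kn^ke^{-cn}$. We fix such a field.

\subsection{Green function and capacity.}

\begin{lem}\label{green}
The Green function of $L$ in any disc contained in $B_R$ satisfies
$G(x,y)\le R^{o(1)}|x-y|^{-\zeta}$.
\end{lem}

\begin{proof}
By monotonicity it suffices to treat $g=G(x,\cdot)$ in $B(x,2R)$. Away from $x$ it
solves $L^*g=0$. Let $\bar g(\rho)=\max_{|y-x|\ge\rho}g(y)$. Testing the equation
against $g\wedge\bar g(\rho)$ gives
$\int_{|y-x|\ge\rho}|\nabla g|^2\le2\bar g(\rho)$. Cover $A(x;\rho,2\rho)$ by a
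bounded number of discs of radius $\rho/8$. For $\rho\le R/2$ we obtain
\begin{equation}\label{step}
\bar g(\rho)-\bar g(2\rho)\le C\big(\Lambda\rho^{-\zeta}\bar g(\rho/2)\big)^{1/2}.
\end{equation}
This also holds for $\rho=R$. Indeed, the oscillation on $\partial B(x,R)$ is
bounded in the same way. The layer at distance between $r/2$ and $r$ from
$\partial B(x,2R)$ is covered by $CR/r$ discs of radius $r/16$. By
Cauchy--Schwarz, the mean of $g$ over circles changes across this layer by at most
$C(r/R)^{1/2}(\Lambda r^{-\zeta}\bar g(R/2))^{1/2}$. Since $\zeta<1$, the sum over
$r=2^{-j}R$ is comparable to its first term.

Let $K=\sup\rho^\zeta\bar g(\rho)$, over $\rho=2^{-j}R$, $j\ge0$. It is finite
because the singularity of $g$ is logarithmic. Summing \eqref{step} gives
$K\le C(\Lambda K)^{1/2}$, so $K\le C\Lambda$.
\end{proof}

In particular $\sup_xE_x\tau_R\le R^{z+o(1)}$. The Markov property then gives the
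second bound in \eqref{tails}.

Let $\phi$ solve $L\phi=0$ in $A(\rho,8\rho)$, with $\phi=1$ on $B_\rho$ and
$\phi=0$ outside $B_{8\rho}$. Define $\phi^*$ in the same way with $L^*$. The flux
$\frac12\int|\nabla\phi|\,ds$ through either boundary circle equals
$\frac12\int|\nabla\phi|^2$, and the same is true for $\phi^*$.

\begin{lem}\label{cap}
If $\CC(\rho)$ holds, then $\int|\nabla\phi|^2$ and $\int|\nabla\phi^*|^2$ are at
most $\rho^{\zeta+o(1)}$.
\end{lem}

\begin{proof}
We treat $\phi$. Let $w$ be Lipschitz, equal to $1$ on $B_\rho$ and to $0$ outside
$B_{8\rho}$. Testing the equation against $\phi-w$ gives
\[
e:=\int|\nabla\phi|^2=\int\nabla\phi\cdot\nabla w-2\int w\,V\cdot\nabla\phi .
\]

Suppose that $\zeta=D-H$. For almost every $\lambda$ in an interval of length
$\rho^H$, there is an innermost closed streamline of level $\lambda$ in
$A(\rho,2\rho)$ that surrounds $B_\rho$. Let $U_\lambda$ be its inside, and put
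$w=\rho^{-H}\int1_{U_\lambda}d\lambda$. By the coarea formula,
$\nabla w=\pm\rho^{-H}\nabla\psi$ on the union of these streamlines, and
$\nabla w=0$ elsewhere. Hence $V\cdot\nabla w=0$, and the last integral above
vanishes. By \eqref{area}, $e\le\int|\nabla w|^2\le\rho^{D-H+o(1)}$.

Suppose that $\zeta=H$. Take for $w$ a smooth cutoff at scale $\rho$, with gradient
supported in $A(3\rho,4\rho)$. Then
$\int wV\cdot\nabla\phi=-\int\psi\,\nabla^\perp w\cdot\nabla\phi$. Split each
$\psi\,\partial_iw$ into a bounded number of functions supported in squares of side
$\rho/100$, with $H$-H\"older constant at most $C\rho^{-1}\log\rho$. Apply Lemma
\ref{young} with $l_0=1$ on the segments across these squares, and integrate over
their position. With the oscillation estimate, this gives
\[
\Big|\int wV\cdot\nabla\phi\Big|\le C\log\rho\,
\Big(e^{1/2}+\sum_{1\le2^j\le\rho}2^{jH}\big(\Lambda2^{-jH}e\big)^{1/2}\Big)
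\le\rho^{H/2+o(1)}e^{1/2}.
\]
Since $\int|\nabla w|^2\le C$, we conclude that $e\le\rho^{H+o(1)}$.
\end{proof}

\subsection{Lower bound for the exit time.}

\begin{lem}\label{slow}
For each $\delta\in(0,1)$ there is $c>0$ such that, if $\rho$ is large, $\CC(\rho)$
holds and $t=\rho^{z-\delta}$, then $E_x\,e^{-\tau_{8\rho}/t}\le\rho^{-c}$ for all
$x\in B_{\rho/2}$.
\end{lem}

\begin{proof}
Call this function $U$. Then $LU=U/t$ and $L(U^2)\ge|\nabla U|^2$. If $F$ is smooth
with values in $[0,1]$, Green's formula bounds $\int\phi^*LF$ by the flux of
$\phi^*$. Taking $F=U$ and $F=U^2$, we get from Lemma \ref{cap}
\[
\int_{B_\rho}\big(U/t+|\nabla U|^2\big)\le\rho^{\zeta+o(1)} .
\]
Let $n=\rho^{\delta/2}$ and $r=\rho/n$, so that $t\le r^z$. By the maximum
principle, each circle $\partial B_s$ with $\rho/2\le s\le3\rho/4$ contains a point
$y$ with $U(y)\ge U(x)$. Among the discs $B(y,4r)$ we can choose $cn$ disjoint
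ones. On one of them, the integral above is at most $I=\rho^{\zeta+o(1)}/n$.

In this disc write $U=u-\pi$, where $Lu=0$ and $\pi$ is the Green potential of
$U/t$. Then $0\le\pi\le1$, so $\int|\nabla\pi|^2=2\int\pi U/t\le2I$ and
$\int|\nabla u|^2\le CI$. Moreover $\int U\le tI$, and
$\int\pi\le\rho^{o(1)}r^zI$ by Lemma \ref{green}. Bound $u(y)$ by the mean of $u$
over $B(y,r)$ plus its oscillation there:
\[
U(x)\le u(y)\le\rho^{o(1)}\big(r^{-\zeta}I+(r^{-\zeta}I)^{1/2}\big).
\]
Since $r^{-\zeta}I=n^{\zeta-1}\rho^{o(1)}$ and $\zeta<1$, the lemma follows.
\end{proof}

Let $t=R^{(1-\delta)(z-\delta)}$. Apply Lemma \ref{slow} and the strong Markov
property successively at the $k$ radii given by \eqref{many}. We obtain
\[
P_0[\tau_R\le t]\le3\,E_0\,e^{-\tau_R/t}\le3R^{-ck(1-\delta)} .
\]
Since $\delta$ and $k$ are arbitrary, this proves the first bound in \eqref{tails}.

\subsection{Conclusion.}

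If $t$ is large and $R\ge t^{1/(z-\delta)}$, then \eqref{tails} gives
$P_0[\max_{s\le t}|X_s|>R]\le R^{-k}$. Integrating in $R$ yields
$E_0|X_t|^p\le t^{p/z+o(1)}$. The Borel--Cantelli lemma along $t=2^j$ yields
$\limsup\log|X_t|/\log t\le1/z$ almost surely.

For the lower bounds, let $\delta$ be small. By \eqref{many}, for large $R$ there
is $\rho\in[R^{1-2\delta},R^{1-\delta}]$ such that $\CC(\rho)$ holds. The
probability of hitting $B_\rho$ before $\tau_{R^2}$ is the Green potential in
$B_{R^2}$ of a measure on $\partial B_\rho$. By comparison with $\phi$, this measure
has mass at most $\frac12\int|\nabla\phi|^2$. By Lemmas \ref{green} and \ref{cap},
the hitting probability from a point of $\partial B_R$ is therefore at most
\[
R^{o(1)}(\rho/R)^\zeta\le R^{-\delta\zeta/2}.
\]
Combine this with \eqref{tails}. With $P_0$-probability at least $1-R^{-c}$,
\[
|X_t|\ge R^{1-2\delta}\qquad\text{for all }t\in[R^{z+2\delta},R^{2z-\delta}] .
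\]
For $R=2^j$ these intervals cover all large times. The Borel--Cantelli lemma gives
$\liminf\log|X_t|/\log t\ge(1-2\delta)/(z+2\delta)$ almost surely, and the same
estimate gives the corresponding lower bound on $E_0|X_t|^p$. Letting $\delta\to0$
completes the proof of Theorem \ref{diff}. \qed

\end{document}
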